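\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
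\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Unbounded and Infinite Range Factors]{Localization for Random Schr\"odinger Operators Defined by Unbounded and Infinite Range Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discrete one-dimensional Schr\"odinger operators whose potential is a factor of an i.i.d.\ sequence. We show that every non-constant block factor gives, almost surely, pure point spectrum with exponentially decaying eigenfunctions. No moment condition is imposed, which is new even for independent potentials. The same conclusion holds for factors of infinite range with exponentially decaying dependence, provided that the potential has a logarithmic moment, and an example shows that this proviso cannot be deleted. In particular, all non-constant H\"older potentials over the doubling map and the cat map are localized, at every coupling. The proofs use no large deviation estimates for transfer matrices.
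\end{abstract}

\maketitle

\section{Introduction}

Let $v=\{v_n\}_{n\in\Z}$ be a stationary sequence of real random variables, and let $H$ be the self-adjoint operator on $\ell^2(\Z)$ given by
\begin{equation}\label{e.H}
[H\psi](n)=\psi(n+1)+\psi(n-1)+v_n\psi(n).
\end{equation}
One speaks of spectral localization if, almost surely, $H$ has pure point spectrum and its eigenfunctions decay exponentially. For the Anderson model, where the $v_n$ are independent, the earliest proofs \cite{GMP, KuS} required a regular single-site distribution. Much of the later work asks which assumptions on the potential are really needed.

Regularity was removed by Carmona, Klein, and Martinelli \cite{CKM}, under the condition that $\E|v_0|^\gamma<\infty$ for some $\gamma>0$. Other proofs for singular distributions can be found in \cite{SVW, BDF, GK1, JZ}, and non-stationary versions in \cite{GK2, Zie}. The problem of weakening the moment condition was raised in \cite{MS}. The best result we know of is due to Hurtado \cite{Hu}, who assumes that $\E(\log^+|v_0|)^p<\infty$ for some $p>11$.

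Less is known when the values of the potential are dependent. Bourgain and Schlag \cite{BS} treated the doubling map and the cat map at small coupling, on a part of the spectrum. For H\"older sampling functions over a subshift of finite type with a fixed point, Avila, Damanik, and Zhang proved that the Lyapunov exponent has a discrete set of zeros \cite{ADZ1}, and they obtained localization when the sampling function is locally constant or small \cite{ADZ2}. Monotone functions over the doubling map at large coupling are treated in \cite{PWP}. Closest to the present paper is the work of Damanik, Gorodetski, and Kleptsyn \cite{DGK}, who proved localization for all \emph{bounded} non-constant block factors of an i.i.d.\ sequence. In \cite[Remark~1.3(g)]{DGK} they suggest two extensions: to block factors with a finite moment of positive order, and to factors of infinite range.

We obtain both extensions. For the first one, it turns out that no moment is needed. Let $L(E)$ denote the Lyapunov exponent if
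\begin{equation}\label{e.log}
\E\log^+|v_0|<\infty,
\end{equation}
and put $L(E)=+\infty$ if \eqref{e.log} fails.

\begin{theorem}\label{t.block}
Let $\{\xi_n\}_{n\in\Z}$ be i.i.d.\ with distribution $\nu$, let $g:\R^k\to\R$ be any Borel function that is not $\nu^k$-almost everywhere constant, and let
\[
v_n=g(\xi_n,\xi_{n+1},\dots,\xi_{n+k-1}).
\]
Then, almost surely, $H$ has pure point spectrum, and every eigenfunction $\psi$, with eigenvalue $E$, satisfies
\begin{equation}\label{e.decay}
\lim_{|n|\to\infty}\frac{1}{2|n|}\log\big(|\psi(n)|^2+|\psi(n+1)|^2\big)=-L(E)<0.
\end{equation}
\end{theorem}

The case $k=1$ says that the one-dimensional Anderson model is localized for every single-site distribution other than a point mass.

Our second theorem allows dependence of infinite range. Write $\beta(d)\in[0,1]$ for the total variation distance between the joint law of $(v_n)_{n\le0}$ and $(v_n)_{n\ge d}$ and the product of their laws.

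\begin{theorem}\label{t.inf}
Suppose that $v_0$ is not almost surely constant, that \eqref{e.log} holds, and that one of the following conditions is satisfied.
\begin{enumerate}[{\rm (a)}]
\item We have $v_n=g(S^n\xi)$, where $\xi$ is an i.i.d.\ sequence in a standard Borel space $X$, $S$ is the left shift, $g:X^\Z\to\R$ is measurable, and there are $C,\alpha>0$ and $k\in\N$ such that
\begin{equation}\label{e.var}
|g(\xi)-g(\xi')|\le Ce^{-\alpha n}\quad\text{if $n\ge k$ and $\xi_j=\xi'_j$ for all $|j|\le n$.}
\end{equation}
\item We have $\sum_j\beta(2^j)<\infty$.
\end{enumerate}
Then the conclusion of Theorem~\ref{t.block} holds for $H$, and also for its Dirichlet restriction to $\ell^2(\N)$.
\end{theorem}

One would like to have a single statement containing both theorems, with infinite range and no moment condition. That statement is false.

\begin{theorem}\label{t.example}
There are an i.i.d.\ sequence $\xi$ and a function $g$ satisfying \eqref{e.var} such that, for $v_n=g(S^n\xi)$, the operator $H$ almost surely has purely singular continuous spectrum.
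\end{theorem}

Theorem~\ref{t.inf} rests on a general principle: for weakly dependent potentials, positivity of the Lyapunov exponent alone implies localization.

\begin{defi}\label{d.dec}
A stationary sequence $v$ is \emph{decoupling} if there are $\alpha>0$ and numbers $\tau(d)\ge0$ with $\sum_j\tau(2^j)<\infty$ that have the following property. For every $d\in\N$ one can realize $v$ on one probability space with two mutually independent copies $v',v''$ of $v$ so that, with probability at least $1-\tau(d)$,
\[
\sup_{n\le0}|v_n-v'_n|\le e^{-\alpha d}\quad\text{and}\quad\sup_{n\ge d}|v_n-v''_n|\le e^{-\alpha d}.
\]
\end{defi}

\begin{theorem}\label{t.crit}
Let $v$ be decoupling and satisfy \eqref{e.log}. Then, almost surely, $H$ has pure point spectrum on $\{E:L(E)>0\}$, and \eqref{e.decay} holds for all eigenvalues in this set. The same is true on $\ell^2(\N)$.
\end{theorem}

This removes the smallness assumption from the localization results of \cite{BS, ADZ2}.

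\begin{coro}\label{c.hyp}
Let $f$ be a non-constant H\"older function. Spectral localization holds for the potential obtained by sampling $f$ along the orbits of
\begin{enumerate}[{\rm (i)}]
\item the doubling map, with Lebesgue measure (on $\ell^2(\N)$);
\item a topologically mixing subshift of finite type with a fixed point, with the equilibrium state of any H\"older function;
\item the Arnold cat map, with Lebesgue measure.
\end{enumerate}
\end{coro}

Let us describe the proofs. For a fixed energy, Oseledets' theorem says that almost surely all far dyadic blocks of transfer matrices are regular. By weak dependence, the probabilities of irregularity are then summable. The difficulty is that an energy drawn from the spectral measure depends on the potential. However, one regular block makes the spectral measure insensitive, down to an exponentially small resolution, to everything that lies beyond that block. This resolution is fine enough to decide whether a later block is regular. We can therefore treat the energy as fixed, one scale at a time. Since energies are weighted by the spectral measure instead of being counted, summability is all that is required. This gives Theorem~\ref{t.crit} (Section~\ref{s.crit}).

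To deduce Theorem~\ref{t.inf}, we show in Section~\ref{s.zero} that $L$ has only countably many zeros. The outline of this step, namely the invariance principle followed by analyticity in the energy and an inverse spectral argument, comes from \cite{ADZ1}. We have to carry it out without compactness or periodic orbits.

If \eqref{e.log} fails, a different argument is needed (Section~\ref{s.heavy}). We freeze some of the $\xi_n$, as in \cite{DGK}, and prove a Wegner estimate at a resolution dictated by the quantiles of the potential. It implies that, in the determinant of a far box, the large values of the potential outweigh the eigenvalues close to $E$. The proofs of localization are assembled in Section~\ref{s.proof}, and Theorem~\ref{t.example} is proved in Section~\ref{s.example}.

\begin{remark}

\

\begin{enumerate}[a)]
\item Condition (a) of Theorem~\ref{t.inf} covers alloy-type potentials $\sum_j c_j\xi_{n+j}$ with bounded $\xi_n$ of arbitrary distribution and exponentially decaying $c_j$ of arbitrary signs. Condition (b) covers all finitely dependent sequences, whether or not they are block factors, and all functions of stationary geometrically ergodic Markov chains.

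\item The Lyapunov exponent can vanish at some energies, already for block factors \cite[Section~6]{DGK}. So the rate in \eqref{e.decay} is in general not bounded away from zero.

\item Our results concern spectral localization only. We do not extend the dynamical localization statement \cite[Theorem~1.2]{DGK}.

\item Theorem~\ref{t.example} shows that Theorem~\ref{t.inf}(a) needs some restriction on the tail of $v_0$. We do not know whether \eqref{e.log} is the exact threshold, or whether the exponential rate in \eqref{e.var} can be relaxed.
\end{enumerate}
\end{remark}

\section{Transfer Matrices and Spectral Measures}\label{s.prelim}

Throughout, $v$ is stationary and ergodic, and $S$ is the shift on the underlying probability space. For $z\in\C$ and integers $x\le y$ we put
\[
\Pi(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad T_{x,y}(z)=\Pi(z-v_y)\cdots\Pi(z-v_{x+1}),
\]
and $T_n=T_{0,n}$, $T_{-n}=T_{-n,0}^{-1}$ for $n\ge0$. If $\psi$ solves $H\psi=z\psi$, then the vectors $\Psi(n)=(\psi(n+1),\psi(n))^t$ satisfy $\Psi(y)=T_{x,y}(z)\Psi(x)$. We write $u\wedge w=\det(u,w)$. The restriction of $H$ to an interval $B\subset\Z$ is denoted by $H_B$.

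Let $\mu_v$ be the average of the spectral measures of $\delta_0$ and $\delta_1$. It is a maximal spectral measure for $H$. Its Borel transform $F_v(z)=\int(t-z)^{-1}d\mu_v(t)$ satisfies
\begin{equation}\label{e.poisson}
\mu_v([E-\eta,E+\eta])\le2\eta\im F_v(E+i\eta).
\end{equation}
The measure $N=\E\mu_v$ is the density of states. We will mostly work with the probability measure
\[
Q(dv,dE)=\Prob(dv)\,\mu_v(dE),
\]
whose marginals are $\Prob$ and $N$. On the half-line, $\mu_v$ stands for the spectral measure of $\delta_1$.

We use the following standard facts; see \cite{CL, PF}.
\begin{itemize}
\item[(F1)] (Shnol's theorem.) For $\mu_v$-almost every $E$, the equation $H\psi=E\psi$ has a non-zero polynomially bounded solution.
\item[(F2)] The density of states has no atoms. For all finite $B$ and all intervals $I$, the expectation of $\#(\sigma(H_B)\cap I)$ differs from $|B|N(I)$ by at most an absolute constant.
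\item[(F3)] Under \eqref{e.log}, $L(z)=\lim\frac1n\E\log\|T_n(z)\|$ is positive for $z\in\C\setminus\Sigma$, where $\Sigma$ is the almost sure spectrum. Almost surely, $\Sigma$ is the essential spectrum of both $H_{[1,\infty)}$ and $H_{(-\infty,0]}$.
\item[(F4)] (Furstenberg \cite{F}.) A subgroup of $\SL(2,\R)$ that preserves a probability measure on $\CP^1$ preserves a set of one or two points of $\CP^1$.
\end{itemize}

Eigenvalues of $H$ are simple, and each of them is an atom of $\mu_v$. Hence, by (F1), localization with the rate \eqref{e.decay} on a Borel set $K$ follows from this statement: \emph{for $Q$-almost every $(v,E)$ with $E\in K$, every non-zero polynomially bounded solution satisfies \eqref{e.decay}.} All our hypotheses, as well as $\mu_v$ and $L$, are invariant under the reflection $n\mapsto1-n$. So it is enough to consider $n\to+\infty$.

Assume \eqref{e.log} and $L(E)>0$. By Oseledets' theorem, almost surely there are two solutions with Wronskian $1$ and with $\|\Psi_{1,2}(n)\|=e^{\pm L(E)n+o(n)}$ as $n\to+\infty$. Expressing $T_{x,y}$ through them, we see that for each such $E$, almost surely,
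\begin{equation}\label{e.osel}
\max_{0\le x\le y\le n}\big|\log\|T_{x,y}(E)\|-L(E)(y-x)\big|=o(n).
\end{equation}

We close this section with three deterministic lemmas. Given $\lambda>0$ and $B=(a,b]$, let
\[
D_B(v,z)=\max_{a\le x\le y\le b}\big|\log\|T_{x,y}(z)\|-\lambda(y-x)\big|.
\]

\begin{lemma}\label{l.stable}
If $D_B(v,z)\le\Delta$ and $|z-z'|+\max_{n\in B}|v_n-v'_n|\le e^{-3\Delta}/(4|B|)$, then $D_B(v',z')\le\Delta+1$.
\end{lemma}

\begin{proof}
Put $\delta=e^{-3\Delta}/(4|B|)$. Each factor of the perturbed product $T'_{x,y}$ differs from the unperturbed one by a matrix of norm at most $\delta$. Expand the product. A term containing $r$ such differences has norm at most $\delta^re^{(r+1)\Delta+\lambda(y-x)}$. Thus
\[
\|T'_{x,y}-T_{x,y}\|\le e^{\Delta+\lambda(y-x)}\big((1+\delta e^\Delta)^{|B|}-1\big)\le\tfrac12e^{-\Delta+\lambda(y-x)}\le\tfrac12\|T_{x,y}\|.\qedhere
\]
\end{proof}

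\begin{lemma}\label{l.three}
If $D_{(a,b]}(v,E)\le\Delta$, then every solution at energy $E$ satisfies
\[
\|\Psi(x)\|\le e^{2\Delta}\big(e^{-\lambda(x-a)}\|\Psi(a)\|+e^{-\lambda(b-x)}\|\Psi(b)\|\big),\qquad a\le x\le b.
\]
\end{lemma}

\begin{proof}
Normalize $\|\Psi(x)\|=1$, and pick a unit vector $u$ with $\Psi(x)\wedge u=1$. For any $w$ we have $T_{a,x}w=(T_{a,x}w\wedge u)\Psi(x)+(\Psi(a)\wedge w)u$. Applying $T_{x,b}$ gives
\[
\|T_{a,b}\|\le\|T_{a,x}\|\,\|\Psi(b)\|+\|T_{x,b}\|\,\|\Psi(a)\|.
\]
Now insert the bounds on the three norms.
\end{proof}

\begin{lemma}\label{l.barrier}
Let $1\le a<b$ and $\eta=\im z>0$, and suppose that $|v_n-v'_n|\le\delta$ for all $n\le b$. Then, on the line and on the half-line,
\[
|F_v(z)-F_{v'}(z)|\le\eta^{-2}\big(2\|T_{a,b}(z)\|^{-1}+\delta\big),
\]
where the transfer matrix is that of $v$.
\end{lemma}

\begin{proof}
By the resolvent identity, changing $v'$ to $v$ at the sites $n\le b$ changes $F_{v'}(z)$ by at most $\delta\eta^{-2}$. So assume $\delta=0$. For $x\in\{0,1\}$ let $\psi=(H-z)^{-1}\delta_x$ and $\psi'=(H'-z)^{-1}\delta_x$. Green's identity on the sites $n\le b$ gives
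\[
|\psi(x)-\psi'(x)|=|\Psi(b)\wedge\Psi'(b)|=|\Psi(a)\wedge\Psi'(a)|.
\]
The vectors $\Psi(a),\Psi'(a)$ and their images $\Psi(b),\Psi'(b)$ under $T_{a,b}(z)$ have norm at most $\eta^{-1}$. So the components of $\Psi(a)$ and $\Psi'(a)$ along the most expanded direction are at most $\eta^{-1}\|T_{a,b}(z)\|^{-1}$, and the claim follows.
\end{proof}

\section{From Positive Exponent to Localization}\label{s.crit}

In this section we prove Theorem~\ref{t.crit}. The only property of $N=\E\mu_v$ that we use is that it is a probability measure, so the proof applies to the half-line as well. A decoupling sequence is mixing: this is clear for bounded Lipschitz functions of finitely many $v_n$, and such functions are dense in $L^2$.

Fix $\lambda>0$, integers $s\ge3$ and $R\ge1$, and put $\kappa=\min(\lambda,\alpha)/20$. Fix also $0<\eps\le\kappa/20$, and let
\[
K=\{E\in[-R,R]:|L(E)-\lambda|\le2^{-s-1}\eps\}.
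\]
Our scales are
\[
\ell_j=2^j,\qquad B_j=(\ell_j,2^s\ell_j],\qquad\eta_j=e^{-2\kappa\ell_j},\qquad\tau_j=\tau(\ell_j/2).
\]
A translate $B$ of $B_j$ is called \emph{$r$-regular} for $(v,z)$ if $D_B(v,z)\le r\eps\ell_j$. Since $15\eps<\kappa$, Lemma~\ref{l.stable} gives the following for all large $j$ and all $r\le5$:
\begin{equation}\label{e.stab}
\begin{gathered}
\text{a perturbation of $(v,z)$ of total size at most $3\sqrt{\eta_j}$}\\
\text{leaves an $r$-regular translate of $B_j$ $(r+1)$-regular.}
\end{gathered}
\end{equation}
We only consider such $j$. We will apply Definition~\ref{d.dec}, suitably translated, with $d=\ell_j/2$. The resulting error is $e^{-\alpha\ell_j/2}\le\eta_j^5$. Let
\[
\delta_j(E)=\Prob\big(B_j\text{ is not $3$-regular for }(v,E)\big).
\]

\begin{lemma}\label{l.sum}
For every $E\in K$ we have $\sum_j\delta_j(E)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{e.osel} there is $j_0$ such that, with probability at least $1/2$, all $B_i$ with $i\ge j_0$ are $1$-regular. For $j\ge j_0$, let $\mA_j$ be the event that $B_j$ is not $2$-regular, while all $B_i$ with $j_0\le i\le j-s-1$ are. If $\mA_j$ occurs, then $j$ exceeds the first index $i\ge j_0$ for which $B_i$ is not $2$-regular by at most $s$. Hence $\sum_j\Prob(\mA_j)\le s+1$.

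The blocks $B_i$ with $i\le j-s-1$ lie in $(0,\ell_j/2]$. Take independent copies $v'$ and $v''$ that approximate $v$ on $n\le\ell_j/2$ and on $n\ge\ell_j$, respectively. Suppose that the approximation succeeds, that these $B_i$ are $1$-regular for $v'$, and that $B_j$ is not $3$-regular for $v''$. Then $\mA_j$ occurs, by \eqref{e.stab}. Therefore $\Prob(\mA_j)\ge\frac12\delta_j(E)-\tau_j$, and we sum over $j$.
\end{proof}

The next proposition passes from a fixed energy to an energy drawn from the spectral measure.

\begin{prop}\label{p.main}
For $Q$-almost every $(v,E)$ with $E\in K$, there is $n_0\in\N$ such that $n_0+B_j$ is $5$-regular for $(v,E)$ for all large $j$.
\end{prop}

\begin{proof}
Let $\theta>0$, let $j_0$ be large, and put
\[
K'=\Big\{E\in K:\sum_{j\ge j_0}\delta_j(E)\le\theta\Big\}.
\]
By Lemma~\ref{l.sum}, these sets increase to $K$ as $j_0\to\infty$. For an integer $n_0$ to be chosen below, let
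\[
\mB_j=\{(v,E):E\in K'\text{ and $n_0+B_j$ is not $5$-regular for }(v,E)\}.
\]
We will bound $Q(\bigcup_{j\ge j_0}\mB_j)$. Constants $C$ do not depend on $\theta$, $j_0$, or $n_0$.

Partition $\R$ into intervals of length $\eta_j$, and let $\mathcal I_j$ be the set of those that meet $K'$. There are at most $C/\eta_j$ of them. For $I\in\mathcal I_j$ pick $E_I\in I\cap K'$, and let $p_I$ be the probability that $B_j$ is not $4$-regular for $(v,E_I)$. By \eqref{e.stab},
\begin{equation}\label{e.pI}
p_I\le\delta_j(E)\quad\text{whenever }|E-E_I|\le3\sqrt{\eta_j}.
\end{equation}

\emph{Step 1: the first scales.} By \eqref{e.stab},
\[
Q(\mB_j)\le\sum_{I\in\mathcal I_j}\E\big[\mu_v(I)\,\mathbf 1\{n_0+B_j\text{ is not $4$-regular for }(v,E_I)\}\big].
\]
By mixing, the right-hand side tends to $\sum_IN(I)p_I\le\theta$ as $n_0\to\infty$. We fix $n_0$ so that $Q(\mB_j)\le2\theta$ for $j_0\le j\le j_0+s$.

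\emph{Step 2: one later scale.} Let $j>j_0+s$. Take independent copies $v'$ and $v''$ that approximate $v$ on $n\le n_0+\ell_j/2$ and on $n\ge n_0+\ell_j$, respectively. Suppose that the approximation succeeds, and that $(v,E)\in\mB_j\setminus\mB_{j-s-1}$ for some $E\in I\in\mathcal I_j$. Put $z_I=E_I+i\eta_j$. Then \eqref{e.stab} has two consequences.

First, $n_0+B_j$ is not $4$-regular for $(v'',E_I)$.

Second, $n_0+B_{j-s-1}$ is $6$-regular for $(v,z_I)$. This block ends at $n_0+\ell_j/2$ and has length at least $\frac7{16}\ell_j$. So its transfer matrix at $z_I$ has norm at least $e^{8\kappa\ell_j}=\eta_j^{-4}$. Lemma~\ref{l.barrier} gives $|F_v(z_I)-F_{v'}(z_I)|\le3\eta_j^2$, and then, by \eqref{e.poisson},
\[
\mu_v(I)\le2\eta_j\im F_{v'}(z_I)+6\eta_j^3.
\]

Thus, when the approximation succeeds, the $\mu_v$-measure of the set of $E$ with $(v,E)\in\mB_j\setminus\mB_{j-s-1}$ is at most
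\[
\sum_{I\in\mathcal I_j}\big(2\eta_j\im F_{v'}(z_I)+6\eta_j^3\big)\,\mathbf 1\{n_0+B_j\text{ is not $4$-regular for }(v'',E_I)\}.
\]
Since $v'$ and $v''$ are independent, taking expectations gives
\begin{equation}\label{e.key}
Q(\mB_j\setminus\mB_{j-s-1})\le\tau_j+C\eta_j^2+\int\sum_{I\in\mathcal I_j}\frac{2\eta_j^2\,p_I}{(t-E_I)^2+\eta_j^2}\,dN(t).
\end{equation}

\emph{Step 3: summation.} Fix $t\in\R$. There is one point $E_I$ in each interval, so
\[
\sum_{I\in\mathcal I_j}\frac{2\eta_j^2}{(t-E_I)^2+\eta_j^2}\le C,
\]
and the terms with $|t-E_I|>\sqrt{\eta_j}$ contribute at most $C\sqrt{\eta_j}$ to this sum. Given $j_1$, choose $E^*\in K'$ with $|t-E^*|\le\dist(t,K')+\sqrt{\eta_{j_1}}$. If $j\le j_1$, $I\in\mathcal I_j$, and $|t-E_I|\le\sqrt{\eta_j}$, then $|E^*-E_I|\le3\sqrt{\eta_j}$, and so $p_I\le\delta_j(E^*)$ by \eqref{e.pI}. Consequently, the integrands in \eqref{e.key} for $j_0+s<j\le j_1$ add up to at most
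\[
C\sum_{j\ge j_0}\big(\delta_j(E^*)+\sqrt{\eta_j}\big)\le C\theta+C\sum_{j\ge j_0}\sqrt{\eta_j}.
\]
This bound does not depend on $t$ or $j_1$. Together with Step~1, it yields
\[
Q\Big(\bigcup_{j\ge j_0}\mB_j\Big)\le C\theta+C\sum_{j\ge j_0}\big(\tau_j+\sqrt{\eta_j}\big).
\]
The set where the proposition fails has $Q$-measure at most this quantity plus $N(K\setminus K')$. Let $j_0\to\infty$, and then $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.crit}]
Let $(v,E)$ and $n_0$ be as in Proposition~\ref{p.main}, and let $\psi\ne0$ be a polynomially bounded solution. For large $x$, choose $j$ with $2^{s-2}\ell_j\le x-n_0\le2^{s-1}\ell_j$. The distance from $x$ to either end of $n_0+B_j$ is at least $(1-2^{2-s})(x-n_0)$. So Lemma~\ref{l.three} gives
\[
\limsup_{x\to+\infty}\tfrac1x\log\|\Psi(x)\|\le-(1-2^{2-s})\lambda+10\eps.
\]
On the other hand, splitting $T_x$ at the points $n_0+\ell_j$ gives $\log\|T_x\|\le(\lambda+10\eps)x+O(1)$. Since $\|\Psi(x)\|\ge\|\Psi(0)\|/\|T_x\|$, the corresponding lower limit is at least $-\lambda-10\eps$.

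Now let $\lambda$ and $\eps$ run over the admissible rationals, and $s$ and $R$ over the integers. Every $E$ with $L(E)>0$ lies in sets $K$ with $s$ arbitrarily large and $\eps$ arbitrarily small. Hence $\frac1x\log\|\Psi(x)\|\to-L(E)$ for $Q$-almost every $(v,E)$ with $L(E)>0$. As explained in Section~\ref{s.prelim}, this proves the theorem.
\end{proof}

\section{The Zeros of the Lyapunov Exponent}\label{s.zero}

Let $\mZ=\{E\in\R:L(E)=0\}$. Throughout this section we assume the hypotheses of Theorem~\ref{t.inf}. We write $\omega$ for $\xi$ in case (a) and for $v$ in case (b), and we put $A(\omega;z)=T_1(z)$.

\begin{prop}\label{p.zero}
Every point of $\mZ$ is isolated in $\mZ$. In particular, $\mZ$ is countable.
\end{prop}

Suppose, to the contrary, that distinct points $E_j\in\mZ$ converge to $E_0\in\mZ$. We show that this produces absolutely continuous spectrum (Lemmas~\ref{l.conj} and~\ref{l.ac}), and that there is none (Lemma~\ref{l.noac}). We need Ledrappier's invariance principle \cite{Le}; see also \cite{AV}.

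\begin{theorem}[Ledrappier]\label{t.led}
Let $S$ be an invertible ergodic transformation of a standard probability space, and let $A$ be an $\SL(2,\R)$-valued cocycle with $\log\|A\|$ integrable and with zero Lyapunov exponent. Suppose that $A$ is measurable with respect to a $\sigma$-algebra $\mF$ such that $S^{-1}\mF\subset\mF$ and the $S^n\mF$, $n\ge0$, generate the full $\sigma$-algebra. Then every measurable family $m_\omega$ of probability measures on $\RP^1$ with $A(\omega)m_\omega=m_{S\omega}$ almost surely is $\mF$-measurable, up to a null set.
\end{theorem}

Such invariant families always exist, by the Krylov--Bogolyubov argument.

\begin{lemma}\label{l.conj}
There are a disc $U\subset\C$ centered at $E_0$ and holomorphic maps $W(\omega;\cdot):U\to\SL(2,\C)$, measurable in $\omega$ and real for real $z$, with the following property. For each $E_j\in U$, the matrix
\[
\widehat A(\omega;E_j):=W(S\omega;E_j)^{-1}A(\omega;E_j)W(\omega;E_j)
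\]
almost surely preserves a non-random probability measure on $\RP^1$.
\end{lemma}

\begin{proof}
For each $j$ fix an invariant family $m_\omega$ for $A(\cdot\,;E_j)$; we omit $j$ from the notation. It is enough to find $W$, the same for all $j$, such that $W(\omega;E_j)^{-1}m_\omega$ is almost surely constant.

\emph{Case (b).} Theorem~\ref{t.led}, applied to $S$ and to $S^{-1}$, shows that
\[
m_v=m^+\big((v_n)_{n>0}\big)=m^-\big((v_n)_{n\le0}\big)
\]
for some measurable maps $m^\pm$. Choose $d$ with $\beta(d+1)<1$, and write $v=(a,w,b)$ with $a=(v_n)_{n\le0}$, $w=(v_1,\dots,v_d)$, and $b=(v_n)_{n>d}$. If $T_w$ denotes the transfer matrix of the word $w$, then almost surely $m^+(b)=T_w(E_j)m^-(a)$ for all $j$.

Since $\beta(d+1)<1$, we can fix $a_0$ such that this identity holds almost surely given $a=a_0$, and such that the conditional law of $b$ given $a=a_0$ is not singular with respect to the law of $b$. Conditioning further on $b$, we find a set $Y$ with $\Prob(b\in Y)>0$ and a measurable map $b\mapsto w(b)$ such that
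\[
m^+(b)=T_{w(b)}(E_j)m^-(a_0)\quad\text{for all $b\in Y$ and all $j$.}
\]
Let $t\ge0$ be the first time at which $b_t=(v_n)_{n>t}$ lies in $Y$. Then $W=T_t^{-1}T_{w(b_t)}$ has the required property, for any disc $U$.

\emph{Case (a).} We use non-uniform holonomies, as in \cite{V, ADZ1}. Choose $m$ with $\E\log\|T_m(E_0)\|<\alpha m/4$. By dominated convergence, $\E\sup_{z\in U}\log\|T_m(z)\|<\alpha m/4$ for a small disc $U$. By the subadditive ergodic theorem, almost surely,
\begin{equation}\label{e.slow}
\sup_{n\in\Z}\,\sup_{z\in U}\,e^{-\alpha|n|/4}\|T_n(\xi;z)\|<\infty.
\end{equation}

Consider two potentials with $|v_n-v'_n|\le Ce^{-\alpha n}$ and $\|T_n\|\le\Lambda e^{\alpha n/4}$ for $n\ge0$. With $P=\mathrm{diag}(1,0)$ we have
\[
T_n^{-1}T'_n=\big(I+(v_n-v'_n)T_n^{-1}PT_{n-1}\big)\,T_{n-1}^{-1}T'_{n-1}.
\]
The first factor is within $C\Lambda^2e^{-\alpha n/2}$ of the identity. So $T_n^{-1}T'_n$ converges, and it is bounded in terms of $C$, $\Lambda$, and $\alpha$ only.

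Fix a symbol $x_0\in X$. Let $\xi^+$ be obtained from $\xi$ by replacing all $\xi_i$ with $i<-k$ by $x_0$, and let $\mF=\sigma(\xi_i:i\ge-k)$. By \eqref{e.var} and \eqref{e.slow}, the observation above shows that
\[
W^+(\xi;z)=\lim_{n\to+\infty}T_n(\xi;z)^{-1}T_n(\xi^+;z)
\]
exists almost surely and is holomorphic on $U$. It also shows that the sets
\[
Y_\Lambda=\{\xi:\|T_n(\xi^+;z)\|\le\Lambda e^{\alpha n/4}\text{ for all }n\ge0,\ z\in U\}\in\mF
\]
exhaust a set of full measure and, with the roles of $\xi$ and $\xi^+$ exchanged, that $W^+$ is bounded on each $Y_\Lambda$. The conjugated cocycle
\[
W^+(S\xi)^{-1}A(\xi)W^+(\xi)=\lim_{n\to+\infty}T_n((S\xi)^+)^{-1}T_{n+1}(\xi^+)
\]
is $\mF$-measurable.

Take $z=E_j$ and induce this cocycle on $Y_\Lambda$. Since $W^+$ is bounded there, the induced cocycle is log-integrable (by Kac's formula) and has zero exponent. Return times are $\mF$-measurable, so the trace of $\mF$ on $Y_\Lambda$ satisfies the hypotheses of Theorem~\ref{t.led} for the induced map. Hence $W^+(\xi;E_j)^{-1}m_\xi$ is $\mF$-measurable on every $Y_\Lambda$, and thus almost everywhere. Reversing time, we obtain $W^-$ such that $W^-(\xi;E_j)^{-1}m_\xi$ depends only on $a=(\xi_i)_{i\le k}$.

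Put $b=(\xi_i)_{i>k}$ and $W_1(\xi)=T_{2k+1}(\xi)^{-1}W^+(S^{2k+1}\xi)$. By invariance of the family, $W_1(\xi;E_j)^{-1}m_\xi$ depends only on $b$. So almost surely, for all $j$,
\[
m_{(a,b)}=W_1(a,b;E_j)\,m^+(b)=W^-(a,b;E_j)\,m^-(a).
\]
As $a$ and $b$ are independent, we can fix $a_0$ for which this holds for almost every $b$. Then $W(a,b)=W_1(a,b)W_1(a_0,b)^{-1}W^-(a_0,b)$ sends $m^-(a_0)$ to $m_{(a,b)}$.
\end{proof}

\begin{lemma}\label{l.ac}
Almost surely, at least one of $H_{[1,\infty)}$ and $H_{(-\infty,0]}$ has non-empty absolutely continuous spectrum.
\end{lemma}

\begin{proof}
Consider the law of $\widehat A(\omega;\cdot)$ on the space of holomorphic maps $U\to\SL(2,\C)$, with the topology of locally uniform convergence. Let $\Gamma$ be the group generated by its support. At each $E_j\in U$, all elements of $\Gamma$ are real and preserve one probability measure. By (F4), their squares have a common eigenvector at $E_j$. So for $\gamma_1,\gamma_2\in\Gamma$ the identity
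\[
\tr\big(\gamma_1^2\gamma_2^2\gamma_1^{-2}\gamma_2^{-2}\big)=2
\]
holds at all $E_j\in U$, and hence on $U$.

View $\Gamma$ as a subgroup of $\SL(2,\mathbb K)$, where $\mathbb K$ is the field of meromorphic functions on $U$. The identity above shows that $\Gamma$ is not Zariski dense. A proper algebraic subgroup of $\SL_2$ has solvable identity component, so $\Gamma$ has a finite orbit on the projective line over the algebraic closure of $\mathbb K$. This orbit and its Galois conjugates are the roots of a square-free binary form $q$ over $\mathbb K$, and $q\circ\gamma$ is a multiple of $q$ for all $\gamma\in\Gamma$. We may take the coefficients of $q$ holomorphic. Outside a discrete subset of $U$, the form $q_z$ is non-zero and has simple roots. We can therefore choose $j$ and a disc $U'\subset U$ centered at $E_j$ on which the roots are holomorphic maps $f_1,\dots,f_r:U'\to\CP^1$. Almost surely, they are permuted by $\widehat A(\omega;z)$.

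Fix $z\in U'$ with $\im z>0$. The finite sets $\{W(\omega;z)f_i(z):1\le i\le r\}$ form an invariant family for $A(\cdot\,;z)$. By (F3) we have $L(z)>0$. The two Oseledets directions are those of the solutions that are square-summable at $+\infty$ and at $-\infty$. Any other direction converges to the unstable one under forward iteration, so by Poincar\'e recurrence it cannot belong to a finite invariant family. Hence $W(\omega;z)f_1(z)$ is almost surely one of these two directions.

Apply this to a countable dense set of $z$ and use the identity theorem. We find that, almost surely, the Weyl function of one of the two half-line operators coincides for $\im z>0$ with a meromorphic function on $U'$. If this function were real on $U'\cap\R$, that operator would have discrete spectrum in $U'$. This is impossible, since $E_j\in\mZ\subset\Sigma$ lies in its essential spectrum by (F3). So the function is non-real on some interval, which gives absolutely continuous spectrum.
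\end{proof}

\begin{lemma}\label{l.noac}
Almost surely, neither half-line operator has absolutely continuous spectrum.
\end{lemma}

\begin{proof}
If $v_0$ is not essentially bounded, then almost surely $v$ is unbounded on both half-lines, and the claim is the theorem of Simon and Spencer \cite{SS}. So let $v_0$ be bounded, and suppose that absolutely continuous spectrum occurs with positive probability.

\emph{Case (b).} By Kotani's theorem \cite{Si}, $v$ is almost surely a function of $(v_n)_{n\le0}$. Since $\beta(d)<1$ for some $d$, the law of $(v_n)_{n\ge d}$ then has an atom. By recurrence and ergodicity, $v$ is periodic. Being mixing, it is constant, which is a contradiction.

\emph{Case (a).} Let $\mathcal V\subset\R^\Z$ be the support of the law of $v$, a compact set. Almost surely, it is the set of limit points of the shifts of $v$ in either direction. Remling's theorem \cite{R} states that all such limit points are reflectionless on the essential support of the absolutely continuous spectrum of the corresponding half-line operator. So every $w\in\mathcal V$ is reflectionless on a set of positive Lebesgue measure. We will construct $w\in\mathcal V$ for which this fails.

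For $r\ge k$, let $g_r(\xi)$ be the value of $g$ after all $\xi_i$ with $|i|>r$ are replaced by $x_0$. Then $|g-g_r|\le Ce^{-\alpha r}$.

First we show that $\mathcal V$ contains a constant sequence, using an argument from \cite{AF}. The function $\phi=\lfloor rg_r\rfloor$ of $2r+1$ variables takes finitely many values almost surely. Color each subset of $\{1,\dots,m\}$ of size $2r+1$ by the value of $\phi$ on the corresponding $\xi_i$, listed in order. If $m$ is large, Ramsey's theorem provides a monochromatic set of size $3r$. By exchangeability, $\{1,\dots,3r\}$ is monochromatic with positive probability. On this event, $r$ consecutive values of $v$ lie within $1/r+2Ce^{-\alpha r}$ of each other. Letting $r\to\infty$, we obtain a constant sequence in $\mathcal V$. Subtracting a constant from $g$, we may assume that it is the zero sequence.

Since $g$ is not almost surely zero, there are $\delta>0$ and $r\ge k$ with $Ce^{-\alpha r}<\delta$ and $\Prob(|g_r|>2\delta)>0$. Given $n$ and $\eps>0$, consider the event $\{|g_r(\xi)|>2\delta\}$ and the two events
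\[
\big\{|g_{i-r-1}(S^{\pm i}\xi)|\le\eps+Ce^{-\alpha(i-r-1)}\text{ for all }r+k<i\le n\big\}.
\]
The last two have positive probability because $0\in\mathcal V$. The three events depend on the $\xi_i$ with $|i|\le r$, $i>r$, and $i<-r$, respectively, so they occur together with positive probability. Letting $n\to\infty$ and $\eps\to0$, we obtain $w\in\mathcal V$ with $|w_0|\ge\delta$ and $w_i=O(e^{-\alpha|i|})$.

We now use scattering theory for $w$; see \cite[Chapter~10]{T} and \cite[Section~2]{KS}. Let $H_w$ and $H_0$ be the operators with potentials $w$ and $0$, and write $E=\zeta+\zeta^{-1}$. The Jost solutions $f_\pm(n,\zeta)\sim\zeta^{\pm n}$, $n\to\pm\infty$, are holomorphic for $0<|\zeta|<1+\eps$ with some $\eps>0$, since $w$ decays exponentially. For $|\zeta|=1$, $\zeta\ne\pm1$, we have
\[
f_+(\cdot,\zeta)=a(\zeta)f_-(\cdot,\zeta^{-1})+b(\zeta)f_-(\cdot,\zeta),\qquad|a|^2=1+|b|^2.
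\]
The functions $a$ and $b$ are meromorphic near the unit circle, and $a$ extends to the unit disc as the perturbation determinant $\det\big((H_w-E)(H_0-E)^{-1}\big)$. In particular, $a(0)=1$.

Being reflectionless on a set of positive measure means that $b$ vanishes on a subset of the circle of positive measure. Then $b\equiv0$. So $|a|=1$ on the circle, $a$ has no poles there, and $a\equiv1$ by the maximum principle. But the coefficient of $E^{-2}$ in $\log a$ is $-\frac12\tr(H_w^2-H_0^2)=-\frac12\sum_nw_n^2\ne0$. This is a contradiction.
\end{proof}

Lemmas~\ref{l.ac} and~\ref{l.noac} are incompatible, and Proposition~\ref{p.zero} follows.

\section{Block Factors Without a Logarithmic Moment}\label{s.heavy}

In this section $v$ is a block factor as in Theorem~\ref{t.block}, and we assume that $\E\log^+|v_0|=\infty$. Our goal is the following statement.

\begin{prop}\label{p.heavy}
For $Q$-almost every $(v,E)$, every polynomially bounded solution satisfies $\frac1x\log|\psi(x)|\to-\infty$ as $x\to+\infty$.
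\end{prop}

\subsection{A Spectral Gap}

We represent points of $\CP^1$ by unit vectors and use the metric $d(x,y)=|x\wedge y|$. For $T\in\SL(2,\C)$,
\[
d(Tx,Ty)=\frac{d(x,y)}{\|Tx\|\,\|Ty\|}.
\]
The rotation invariant probability measure $\sigma$ on $\CP^1$ gives mass $r^2$ to balls of radius $r\le1$. The formula $[\pi(T)f](x)=\|T^{-1}x\|^{-2}f(T^{-1}x)$ defines a unitary representation on $L^2(\sigma)$. The use of such representations for random matrix products goes back to \cite{F}; for singular potentials, see \cite{SVW}.

Put $p=9k$, $a_j=(\xi_{jp+1},\dots,\xi_{jp+k})$, and $A_j(z)=T_{jp,(j+1)p}(z)$. If all the $a_j$ are frozen, the $A_j$ become independent, and the law of $A_j$ depends only on $(a_j,a_{j+1})$. For an open set $U\subset\C$ let
\[
\rho_U(a,a')=\sup_{z\in U}\big\|\E[\pi(A_0(z))\mid a_0=a,\ a_1=a']\big\|\le1.
\]

We will use the following algebraic fact \cite[Lemma~4.2]{DGK}. Suppose that any two of three given words in $\R^p$ differ at some position $i<i_0$ and at some position $i>i_0+1$. Then, for all but finitely many $E\in\R$, no point of $\CP^1$ has the same image under the three transfer matrices.

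\begin{lemma}\label{l.gap}
There is a finite set $\mE\subset\R$ such that every $E_0\in\R\setminus\mE$ is the center of a disc $U$ with $\E\rho_U(a_0,a_1)<1$.
\end{lemma}

\begin{proof}
Fix $(a,a')$, and let $\mE_{a,a'}$ be the set of $E_0\in\R$ such that $\rho_U(a,a')=1$ for every disc $U$ centered at $E_0$. We claim that this set is finite. All probabilities in the proof of the claim are conditional on $(a,a')$.

Let $E_0\in\mE_{a,a'}$. There are $z_i\to E_0$ and unit vectors $f_i,h_i$ with $\E\langle\pi(A_0(z_i))f_i,h_i\rangle\to1$. Along a subsequence, $\|\pi(A_0(z_i))f_i-h_i\|\to0$ almost surely, and $|f_i|^2\sigma$ and $|h_i|^2\sigma$ converge weakly to probability measures $\nu_1$ and $\nu_2$. Since $|\pi(T)f|^2\sigma$ is the image of $|f|^2\sigma$ under $T$, we get $A_0(E_0)\nu_1=\nu_2$ almost surely. By continuity, $T_w(E_0)\nu_1=\nu_2$ for all words $w$ in the support of the law of $(v_1,\dots,v_p)$. Apply (F4) to the group generated by the matrices $T_w^{-1}T_{w'}$. We find that all these $T_w(E_0)$ map some set of at most two points onto one and the same set. So among any five of them, three agree at some point of $\CP^1$.

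The variables $v_{ik+1}$, $i\in\{1,2,3,6,7,8\}$, are i.i.d.\ with the law of $v_0$. Take disjoint closed intervals $I_0,I_1$ that both have positive measure for this law. For each $e\in\{0,1\}^3$, the support contains a word whose entries at the first three of these positions, and also at the last three, lie in $I_{e_1}\times I_{e_2}\times I_{e_3}$. Any two of these eight words differ before $i_0=4k+1$ and after $i_0+1$. Choosing five of them and applying the algebraic fact to each triple, we see that $\mE_{a,a'}$ is finite.

Let $\mE$ be the set of energies that belong to $\mE_{a_0,a_1}$ almost surely. Any countable subset of $\mE$ is contained in a single $\mE_{a,a'}$, so $\mE$ is finite. For $E_0\notin\mE$, any sufficiently small disc has the required property.
\end{proof}

A spectral gap controls small balls at any resolution that is fine compared with the norm of the matrix.

\begin{lemma}\label{l.ball}
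For every random $T\in\SL(2,\C)$, all $u,w\in\CP^1$, and all $\Lambda\ge3$,
\[
\Prob\big(\|T\|\le\Lambda,\ d(Tu,w)\le\Lambda^{-10}\big)\le5\,\|\E\pi(T)\|.
\]
\end{lemma}

\begin{proof}
Let $f_u(x)=d(x,u)^{-1}$ if $d(x,u)\ge\Lambda^{-10}$, and $f_u(x)=0$ otherwise. Then $\|f_u\|^2=20\log\Lambda$, and
\[
\langle\pi(T)f_u,f_w\rangle=\int f_u(x)f_w(Tx)\|Tx\|^{-2}\,d\sigma(x)\ge0.
\]
It is enough to show that this is at least $4\log\Lambda$ on the event in question.

Let $r=d(x,u)\in[\Lambda^{-7},\Lambda^{-3}]$, and choose unit representatives with $\|x-u\|\le\sqrt2\,r$. Then $\|Tx-Tu\|\le\sqrt2\,\Lambda^{-2}\le\frac12\|Tu\|$. Also $d(Tx,Tu)\ge\Lambda^{-9}\ge3\Lambda^{-10}$, so that $\Lambda^{-10}\le d(Tx,w)\le\frac43d(Tx,Tu)$. The integrand at $x$ is therefore at least
\[
\frac1r\cdot\frac{3\|Tx\|\,\|Tu\|}{4r}\cdot\frac1{\|Tx\|^2}\ge\frac1{2r^2}.
\]
Integrating against $2r\,dr$ over $[\Lambda^{-7},\Lambda^{-3}]$ gives $4\log\Lambda$.
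\end{proof}

\subsection{A Wegner Estimate}

Put $y_n=\log(1+|v_n|)$ and, for $\ell\ge2$,
\[
q_\ell=\min\{q:\Prob(y_0>q)\le\ell^{-3}\},\qquad t_\ell=48\,\ell q_\ell,\qquad b_\ell=\E\min(y_0,q_\ell).
\]
These sequences are non-decreasing and tend to infinity. Since $\Prob(y_0\ge q_\ell)\ge\ell^{-3}$, we have
\begin{equation}\label{e.quant}
q_\ell\le\ell^3b_\ell,\qquad t_\ell\le48\,\ell^4b_\ell.
\end{equation}
Let $\Omega_\ell$ be the event that $y_n\le q_\ell$ for $1\le n\le\ell$. Its complement has probability at most $\ell^{-2}$, so almost surely $\Omega_\ell$ occurs for all large $\ell$. We write $I(E,t)=[E-e^{-t},E+e^{-t}]$.

\begin{lemma}\label{l.wegner}
Let $U$ be a disc as in Lemma~\ref{l.gap}, and let $J\subset U\cap\R$ be a compact interval. There is $c>0$ such that, for all large $\ell$ and every real random variable $E'$ that depends only on $(\xi_n)_{n>\ell}$,
\[
\E\big[\mathbf 1_{\Omega_\ell}\,\mu_v(J\cap I(E',t_\ell))\big]\le e^{-c\ell}.
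\]
\end{lemma}

\begin{proof}
Put $\Lambda=e^{2\ell q_\ell}$, $\eta=e^{-t_\ell}=\Lambda^{-24}$, $z=E'+i\eta$, and $m=\lfloor\ell/p\rfloor$. We need only consider the event that $I(E',t_\ell)$ meets $J$, on which $z\in U$. Let $T=T_{mp}(z)=A_{m-1}(z)\cdots A_0(z)$. On $\Omega_\ell$ we have $\|T\|\le\Lambda$, if $\ell$ is large.

Let $\psi_\pm$ be the solutions at $z$ that are square-summable at $\pm\infty$, and let $u$ and $w$ be the directions of $\Psi_-(0)$ and $\Psi_+(mp)$. Up to sign, the diagonal Green's function at $n$ equals $\psi_-(n)\psi_+(n)$ divided by the Wronskian. Hence $|F_v(z)|\le1/d(u,T^{-1}w)$. By \eqref{e.poisson}, either $\mu_v(I(E',t_\ell))\le2\sqrt\eta$, or $d(u,T^{-1}w)\le\sqrt\eta$. On $\Omega_\ell$, the second alternative implies $d(Tu,w)\le\Lambda^{-10}$.

Let $\mG$ be generated by $a_0,\dots,a_{m-1}$ and the $\xi_n$ with $n\le0$ or $n>mp$. Then $z$, $u$, and $w$ are $\mG$-measurable, and the factors of $T$ are independent given $\mG$. By Lemma~\ref{l.ball}, the conditional probability that $\Omega_\ell$ and the second alternative both occur is at most $5\prod_{j<m}\rho_U(a_j,a_{j+1})$. The factors with even $j$ are independent. So the expectation in the lemma is at most $2\sqrt\eta+5\,(\E\rho_U)^{m/2}$.
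\end{proof}

\subsection{Proof of Proposition~\ref{p.heavy}}

Since $N(\mE)=0$ by (F2), it is enough to consider $E\in J$, with $J$ as in Lemma~\ref{l.wegner}. We claim that for $Q$-almost every $(v,E)$ with $E\in J$, and for all large $\ell$,
\begin{gather}
\dist(E,\sigma(H_B))>e^{-t_\ell}\quad\text{for all intervals }B\subset(\ell,e^{c\ell/4}],\label{e.nonres}\\
N(I(E,t_\ell))\le e^{-c\ell/2}.\label{e.dos}
\end{gather}
The matrices in \eqref{e.nonres} have at most $e^{3c\ell/4}$ eigenvalues in total, and each of them may serve as $E'$ in Lemma~\ref{l.wegner}. Also, by Fubini's theorem,
\[
\int\mathbf 1_{\Omega_\ell}\mathbf 1_J(E)N(I(E,t_\ell))\,dQ=\int\E\big[\mathbf 1_{\Omega_\ell}\,\mu_v(J\cap I(E',t_\ell))\big]\,dN(E')\le e^{-c\ell}.
\]
Both claims now follow from Markov's inequality and the Borel--Cantelli lemma.

For large $x$ put $r=\lfloor x/2\rfloor$ and $\ell=\lceil\log^2x\rceil$, and let
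\[
B^0=[x-r,x+r],\qquad B^-=[x-r,x-1],\qquad B^+=[x+1,x+r].
\]
These intervals lie in $(\ell,e^{c\ell/4}]$. Almost surely, for all large $x$ and for $B=B^\pm$, we have
\begin{gather}
\sum_{n\in B}y_n\ge\tfrac12rb_\ell,\label{e.lln}\\
\#(\sigma(H_B)\cap I)\le rN(I)+r^{2/3}\quad\text{for all intervals }I.\label{e.count}
\end{gather}
Indeed, the variables $\min(y_n,q_\ell)/b_\ell$ have mean $1$, lie in $[0,\ell^3]$, and are independent along each residue class modulo $k$. By Hoeffding's inequality, \eqref{e.lln} fails with probability at most $ke^{-c'r/\ell^6}$. Next, changing one $\xi_n$ changes the number of eigenvalues of $H_B$ below a given energy by at most $k$. By (F2) and McDiarmid's inequality, this number deviates from the value predicted by $N$ by more than $\frac14r^{2/3}$ with probability at most $2e^{-c'r^{1/3}}$. Applying this at $r$ equally spaced quantiles of $N$ gives \eqref{e.count}, by monotonicity. All the failure probabilities are summable in $x$.

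Let $\lambda_1,\dots,\lambda_r$ be the eigenvalues of $H_B$, where $B=B^\pm$. In increasing order, they are within $2$ of the ordered values of the potential on $B$. So by \eqref{e.lln},
\[
\sum_i\log^+|E-\lambda_i|\ge\tfrac12rb_\ell-C_Jr.
\]
On the other hand, by \eqref{e.nonres} and \eqref{e.count},
\begin{align*}
\sum_i\log^+\frac1{|E-\lambda_i|}&=\int_0^{t_\ell}\#\big(\sigma(H_B)\cap I(E,t)\big)\,dt\\
&\le r\int_0^{t_\ell}N(I(E,t))\,dt+r^{2/3}t_\ell.
\end{align*}
By \eqref{e.quant}, $r^{2/3}t_\ell=o(rb_\ell)$. Splitting the last integral at the points $t_j$ and using \eqref{e.dos} and \eqref{e.quant}, we bound it by
\[
O(1)+48\sum_{2\le j\le\ell}j^4e^{-c(j-1)/2}\,b_j=o(b_\ell).
\]
Here we used that $b_j$ increases to infinity and that the weights are summable. Altogether, $|\det(E-H_{B^\pm})|\ge e^{rb_\ell/3}$ for large $x$.

Let $G=(H_{B^0}-E)^{-1}$. By Cramer's rule and \eqref{e.nonres},
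\[
|G(x,x\pm r)|=\frac{|G(x,x)|}{|\det(E-H_{B^\pm})|}\le e^{t_\ell-rb_\ell/3}\le e^{-rb_\ell/4}.
\]
Finally, every solution satisfies
\[
\psi(x)=-G(x,x-r)\psi(x-r-1)-G(x,x+r)\psi(x+r+1).
\]
Since $b_\ell\to\infty$, the proposition follows.\qed

\section{Proof of Localization}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.inf}]
We first check that $v$ is decoupling. In case (b), a maximal coupling gives this with $\tau=\beta$. In case (a), let $\xi'$ be $\xi$ with the coordinates $i>d/2$ resampled, and let $\xi''$ be $\xi$ with the coordinates $i\le d/2$ resampled independently. These two sequences are independent. By \eqref{e.var}, their potentials satisfy Definition~\ref{d.dec} with $\alpha/3$ in place of $\alpha$, and with $\tau(d)=0$ for large $d$.

By Theorem~\ref{t.crit}, it remains to show that $\mu_v(\mZ)=0$ almost surely. By Proposition~\ref{p.zero}, it is enough to show that a fixed $E\in\mZ$ is almost surely not an eigenvalue. On the line this is (F2). For the half-line, suppose that with positive probability there is a non-zero solution that is square-summable at $+\infty$. By ergodicity it exists almost surely, and it is unique up to a scalar. The function $\phi=\log(\|\Psi(1)\|/\|\Psi(0)\|)$ is integrable, and its Birkhoff sums tend to $-\infty$. By Kesten's theorem \cite{Ke}, this forces $\E\phi<0$. Hence $L(E)\ge-\E\phi>0$, which is a contradiction.
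\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.block}]
If \eqref{e.log} holds, this is a special case of Theorem~\ref{t.inf}(a). Otherwise, apply Proposition~\ref{p.heavy} to $v$ and to its reflection, and use (F1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.hyp}]
Part (i) is Theorem~\ref{t.inf}(a), with $\xi$ the sequence of binary digits.

In (ii), the $\beta$-mixing coefficients of the symbolic sequence decay exponentially \cite[Chapter~1]{Bow}. So, outside an event of exponentially small probability, the sequence can be made to agree with two independent copies of itself on $i\le d/3$ and on $i\ge2d/3$, respectively. As $f$ is H\"older, the potential is decoupling. The set $\mZ$ is discrete by \cite[Theorem~1.1]{ADZ1}, and we conclude by Theorem~\ref{t.crit} and (F2).

Part (iii) reduces to (ii) by a Markov partition, as in \cite{ADZ1, ADZ2}.
\end{proof}

\section{Singular Continuous Spectrum: Example}\label{s.example}

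We prove Theorem~\ref{t.example}. Very high values of the potential will cut the line into nearly decoupled cells. Exponentially small corrections then suffice to bring equal cells into exact resonance, which halves the atoms of the spectral measure at every scale.

\subsection{Cells}

Let the $\xi_n$ take values in $\{0,1,2,\dots\}$, with $\Prob(\xi_0\ge j)=p_j\in(0,2^{-j}]$ for $j\ge1$. A \emph{$j$-cell} is a maximal interval on which $\xi_n<j$. Its \emph{word} is the restriction of $\xi$ to it, and it is \emph{short} if its length is at most $R_j$. Inside each $(j+1)$-cell, group the short $j$-cells with equal words into consecutive pairs, leaving at most one cell unpaired for each word.

We choose $p_1,R_1,p_2,R_2,\dots$ in this order. Take $R_j$ so large that the origin lies in a short $j$-cell with probability at least $1-2p_j$. There are finitely many words of short $j$-cells, and the $(j+1)$-cells have density at most $p_{j+1}$. So if $p_{j+1}<p_j$ is small enough, the origin lies in an unpaired short $j$-cell with probability at most $2^{-j}$. Then, almost surely, the $j$-cell of the origin is short and paired for all large $j$.

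The potential will be
\[
v_n=M_{\xi_n}+\sum_{j\ge1}h_j(n),\qquad0=M_0<M_1<\cdots.
\]
Here $h_j$ vanishes outside the short $j$-cells. On such a cell it depends only on the word and on the position in the cell, and $|h_j|\le\eps_j$, where $\eps_j\le2^{-j}e^{-R_j}$ and $\eps_{j+1}\le\eps_j/2$. Since $h_j(0)$ depends only on the $\xi_i$ with $|i|\le R_j$, condition \eqref{e.var} holds with $\alpha=1$.

For a finite $j$-cell $B$, let $H^j_B$ be the matrix \eqref{e.H} on $B$ with potential $M_{\xi_n}+\sum_{i\le j}h_i(n)$. It depends only on the word of $B$, and its spectrum is simple. For $x\in B$, let $s_j(x)$ be the largest atom of its spectral measure at $\delta_x$.

Call a potential on a finite interval \emph{generic} if the map from potentials to ordered eigenvalues has invertible derivative there. The Jacobian of this map is real-analytic, and it is non-zero when the values of the potential are far apart. So generic potentials are dense. We choose $h_1$ so that all short $1$-cells are generic.

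\subsection{The Inductive Step}

Suppose that $M_0,\dots,M_{j-1}$ and $h_1,\dots,h_j$ are chosen, and that $H^j_B$ is generic for all short $j$-cells $B$. There are finitely many such matrices, so there is $\eta_j\in(0,1)$ such that, for all of them and for all $x\in B$ and $E\in\R$,
\begin{equation}\label{e.eta}
\eta_j\im\langle\delta_x,(H^j_B-E-i\eta_j)^{-1}\delta_x\rangle\le s_j(x)+2^{-j}.
\end{equation}
Fix $\eps_{j+1}\le2^{-j}\eta_j$, subject to the conditions above.

\begin{lemma}\label{l.tune}
For every sufficiently large $M_j$ one can choose $h_{j+1}$ so that all short $(j+1)$-cells are generic, and
\begin{equation}\label{e.half}
s_{j+1}(x)\le\tfrac12s_j(x)+2^{-j}
\end{equation}
whenever $x$ lies in a paired $j$-cell inside a short $(j+1)$-cell.
\end{lemma}

\begin{proof}
It is enough to treat one of the finitely many words of short $(j+1)$-cells. We build $h_{j+1}$ from three corrections, each smaller than $\eps_{j+1}/3$.

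First add a constant to the potential on each pair $P=(B,B')$. Choose the constants so that the spectrum of each pair is disjoint from the spectra of all other $j$-cells in the given $(j+1)$-cell. The $i$-th eigenvalue of the pair $P$ is then a double eigenvalue of the direct sum of the $j$-cell matrices. Surround these double eigenvalues by disjoint closed intervals $I_{P,i}$ that contain no other eigenvalue.

Next, by genericity and the inverse function theorem, we can perturb the potential on the first cell $B$ of each pair so that its $i$-th eigenvalue moves by a prescribed amount $t_{P,i}\in[-\delta,\delta]$. The perturbation is continuous in $t=(t_{P,i})$. We take $\delta$ so small that the eigenvalues stay in the interiors of their intervals, and that the squared entries of the normalized eigenvectors $\psi_{B,i}$ change by less than $2^{-j-1}$.

As $M_j\to\infty$, the resolvent of the matrix of the $(j+1)$-cell converges to that of the direct sum (extended by zero), uniformly in $t$. So for large $M_j$ this matrix has exactly two eigenvalues in $I_{P,i}$, and their spectral subspace is within $o(1)$ of the span of $\psi_{B,i}$ and $\psi_{B',i}$. Both eigenvalues are simple. Let $\phi$ be a normalized eigenvector for the lower one. Then
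\[
\Phi_{P,i}(t)=\|\mathbf 1_B\phi\|^2-\|\mathbf 1_{B'}\phi\|^2
\]
is continuous in $t$. It equals $1+o(1)$ on the face $t_{P,i}=-\delta$, and $-1+o(1)$ on the face $t_{P,i}=\delta$. By the Poincar\'e--Miranda theorem, all the $\Phi_{P,i}$ vanish at a common point $t$.

At this point, $\phi=(\pm\psi_{B,i}\pm\psi_{B',i})/\sqrt2+o(1)$. By orthogonality, the second eigenvector in $I_{P,i}$ has the same form. The eigenvectors whose eigenvalues lie outside $\bigcup_iI_{P,i}$ are $o(1)$ on $B\cup B'$. Hence \eqref{e.half} holds with strict inequality for large $M_j$. A last, arbitrarily small correction makes the potential generic and preserves \eqref{e.half}.
\end{proof}

We fix such an $M_j>M_{j-1}$ with $M_j\ge j+1+2^j/\eta_j$. This completes the construction.

\begin{proof}[Proof of Theorem~\ref{t.example}]
By \eqref{e.half}, almost surely $s_j(0)\to0$. Let $E\in\R$, and let $j\ge|E|$ be so large that the origin lies in a short $j$-cell $B$. Put $z=E+i\eta_j$ and $\psi=(H-z)^{-1}\delta_0$, so that $\|\psi\|\le1/\eta_j$. At the two sites $y$ adjacent to $B$ we have $|v_y-z|\ge2^j/\eta_j$, and the equation at $y$ gives $|\psi(y)|\le2^{1-j}$. On $B$, the potentials of $H$ and $H^j_B$ differ by at most $2\eps_{j+1}\le2^{1-j}\eta_j$. Therefore
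\[
\big\|(H^j_B-z)(\psi|_B)-\delta_0\big\|\le6\cdot2^{-j}.
\]
By \eqref{e.eta}, the mass of the spectral measure of $\delta_0$ at $E$ is at most
\[
\eta_j\im\psi(0)\le s_j(0)+7\cdot2^{-j},
\]
which tends to zero. So, almost surely, this measure has no atoms. By stationarity the same holds for every $\delta_n$, and $H$ has no eigenvalues. The potential is unbounded on both half-lines, so by \cite{SS} there is no absolutely continuous spectrum either.
\end{proof}

\end{document}
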